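\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}

\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Gb}{\overline G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title[Unipotent $\ell$-blocks for all $p$-adic groups]{Unipotent $\ell$-blocks for all reductive $p$-adic groups and all primes $\ell\neq p$}
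\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We list in closed form the unipotent $\ell$-blocks of a connected reductive $p$-adic group, for every prime $\ell\neq p$. The group may be ramified, need not be quasi-split or simply connected, and $\ell$ may be bad. The main tool is an invariant of the blocks of possibly disconnected finite reductive groups: the eigenvalue of Frobenius, taken modulo $\ell$ and modulo the powers of $q$.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a non-archimedean local field $F$ whose residue field has $q$ elements and characteristic $p$, and write $G$ for the group of rational points of a connected reductive $F$-group. Fix also a prime $\ell\neq p$, and call $d$ the multiplicative order of $q$ modulo $\ell$.

Over $\Ql$, the blocks of the category of smooth representations of $G$ are those of Bernstein. Over $\Zl$, several Bernstein blocks may be glued into one $\ell$-block. For $\GL_n$ and its inner forms the gluing is governed by supercuspidal support modulo $\ell$ \cite{Vig,Helm,SS}; see \cite{Cui} for $\mathrm{SL}_n$. For general groups Lanard \cite{Lan1,Lan}, following Dat \cite{Dat}, works with idempotents on the building. This singles out a direct factor $\Rep^1_{\Zl}(G)$, whose blocks are the \emph{unipotent $\ell$-blocks}.

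The main theorem of \cite{Lan} describes these blocks under two hypotheses. The group must be semisimple and simply connected. The prime must be odd, at least $5$ if a reductive quotient involves an exceptional group, and at least $7$ if it involves $E_8$. For classical types $\ell=2$ is treated separately. The answer is an equivalence relation, which is made explicit for $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$.

More recently Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} have shown that the depth zero blocks of any $G$ are the connected components of a graph. To find these components one needs the blocks of disconnected finite reductive groups, studied at good primes in \cite{RSF}, and the way they match along the building. The coarser decomposition over $\overline{\mathbb Z}[1/p]$ is known for tame groups \cite{DF}.

Here we remove both hypotheses of \cite{Lan} and compute the answer for every group. To our knowledge no such list was available.

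\bigskip

Choose a chamber $C$ of the building. A \emph{type} is a pair $(\sigma,\pi)$, where $\sigma$ is a face of $C$ and $\pi$ is a cuspidal unipotent character of the reductive quotient $\Gb_\sigma$. It defines a Harish-Chandra series of $\Gb_\tau$ for each face $\tau$ of $\sigma$, including $\sigma$ itself. \emph{Linkage} is the smallest equivalence relation which identifies two types whenever their series meet a common $\ell$-block of some $\Gb_\tau$.

Write the adjoint group as $G_\ad=\prod G_i$, with $G_i$ absolutely simple over a finite extension $F_i$ of $F$. The linkage classes of $G$ are the products of those of the $G_i$. So suppose for the moment that $G$ is adjoint and absolutely simple. A type has \emph{defect zero} if every character in each of its series has $\ell$-defect zero. We attach to each type a \emph{residue}, as follows.
\begin{itemize}
\item In inner type $A$ there is only one type, and no residue is needed.
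\item In the other classical cases $\pi$ is given by two integers, one at each end of the relative Dynkin diagram. The residue records the integers at those ends for which $\ell$ is a linear prime. It is empty if $\ell=2$.
\item In the exceptional cases, let $\delta$ be the order of the Frobenius $\Fr$ on the affine Dynkin diagram. The residue is the class in $\overline{\mathbb F}{}_\ell^\times/\gen{q^\delta}$ of the eigenvalue of $\Fr^\delta$ attached by Lusztig to $\pi$.
\end{itemize}

\begin{Main}\label{A}
Let $G$ be adjoint and absolutely simple, and let $\ell\ne p$. Two distinct types are linked if and only if both have positive defect and they have the same residue.
\end{Main}

For classical groups, positive defect is decided by an inequality (Proposition \ref{classical}). For exceptional groups it is read off the character degrees.

Let $\Omega$ be the quotient of $G$ by the subgroup generated by the parahoric subgroups. It acts on $C$. When $\Omega\neq1$, a linkage class $\cC$ can carry several blocks. Let $\Omega_\cC$ be the subgroup which fixes pointwise the facets of all types in $\cC$. Still assuming $G$ adjoint and absolutely simple, put
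\[
R(\cC)=\begin{cases}
\Omega_\cC&\text{if $\cC$ has defect zero},\\
\Omega_\cC\cap\gen{\omega_0}&\text{if $\cC$ has positive defect and $(\dagger)$ holds},\\
\{\omega^d:\omega\in\Omega_\cC\}&\text{in all other cases}.
\end{cases}
\]
Condition $(\dagger)$ says that the affine diagram is $\widetilde D_n$, that $\Fr$ exchanges its two forks, and that $d\equiv2\pmod 4$. The element $\omega_0$ flips both forks.

\begin{Main}\label{B}
Let $G$ be any connected reductive group, and let $\ell\neq p$. The characters of $\Omega$ act by twisting on the set of unipotent $\ell$-blocks.
\begin{enumerate}
\item The orbits of this action correspond bijectively to the $\Omega$-orbits of linkage classes.
\item The orbit attached to $\cC=\prod\cC_i$ is a torsor under the character group of
\[
\Omega[\cC]=\{\omega\in\Omega\text{ of finite order prime to }\ell:\ \omega_i\in R(\cC_i)\text{ for all }i\}.
\]
Here $\omega_i$ is the image of $\omega$ in the group $\Omega$ of $G_i$, and $R(\cC_i)$ is computed over $F_i$.
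\end{enumerate}
\end{Main}

For instance, $E_8(F)$ has $19$ unipotent Bernstein blocks and, for $p$ odd, exactly $7$ unipotent $2$-blocks. We do not treat non-unipotent blocks.

\bigskip

Section \ref{sbuilding} reduces the problem to unipotent characters of finite groups. This step is a variant of the criterion of \cite{HKSS}. Section \ref{sfinite} constructs the invariants which keep blocks apart. The main one (Theorem \ref{frob}) is a modular version of Lusztig's theorem on eigenvalues of Frobenius \cite[\S3]{Lus78}. Theorem \ref{A} is proved in Section \ref{slink}, using Lanard's $(d,1)$-series and Enguehard's theorem on bad primes \cite{En}. Theorem \ref{B} is proved in Section \ref{sblocks}, and Section \ref{sex} contains examples.

\section{Notations}

Put $k=\overline{\mathbb F}_\ell$. For irreducible characters of a finite group, $\chi\equiv\chi'$ means that they lie in the same $\ell$-block.

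If $\bH$ is a connected reductive group over $\mathbb F_q$ with Frobenius $\Fr$, we write $H=\bH^\Fr$. The union $\mathcal E_\ell(H,1)$ of the Lusztig series of $\ell$-elements is a union of blocks, by the theorem of Brou\'e and Michel \cite[Thm.~9.12]{CE04}. If $H$ is normal in a finite group $\widetilde H$ acting by algebraic automorphisms, an irreducible character of $\widetilde H$ is called \emph{unipotent} if it lies over a unipotent character of $H$. A block is unipotent if it contains such a character.

The projection $\kappa:G\to\Omega$ is the Kottwitz map, and $\Omega$ is a finitely generated abelian group. The group $\ker\kappa$ is transitive on chambers and preserves the types of vertices. The stabiliser in $\ker\kappa$ of a facet $\sigma$ is the parahoric subgroup $G^\circ_\sigma$ \cite{HR}. We write $G_\sigma^+$ for its pro-$p$ radical, $e_\sigma^+$ for the idempotent of $G_\sigma^+$, and $\Gb_\sigma=G^\circ_\sigma/G_\sigma^+$. The stabiliser $N(C)$ of $C$ satisfies $N(C)/G_C^\circ=\Omega$. We write $\tau\le\sigma$ if $\tau$ is a face of $\sigma$. For $\sigma\le C$, the subgroup of $\Omega$ fixing $\sigma$ pointwise is $\Omega_\sigma$. We call $(C,1)$ the \emph{Iwahori type}.

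Let $X=\Hom(\Omega,\Zl^\times)$. For a finite subgroup $A\subset\Omega$, we write $\widehat A$ for its dual and $A^\perp\subset X$ for its annihilator. We let $K^A_\sigma$ be the pointwise fixer of $\sigma$ in $\kappa^{-1}(A)$, and put $\Gb^A_\sigma=K_\sigma^A/G_\sigma^+$.

The map $G\to G_\ad$ identifies the buildings. On reductive quotients it induces surjections of algebraic groups, and the points of their kernels lift to central elements over $F^{\mathrm{ur}}$. Hence it identifies the unipotent characters.

\section{Blocks and the building}\label{sbuilding}

The aim of this section is to express the unipotent $\ell$-blocks of $G$ through the unipotent characters of the groups $\Gb_\sigma^A$.

\subsection{Three lemmas on finite groups}

The first two lemmas use standard arguments; compare \cite[Thm.~9.12]{CE04} and \cite[\S2]{KM}.

\begin{Lem}\label{simple}
Every simple $k\widetilde H$-module lying over $\mathcal E_\ell(H,1)$ occurs in the reduction of a unipotent character.
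\end{Lem}

\begin{proof}
Let $\Phi$ be the character of its projective cover. The regular character of $H$ is uniform, so $\langle\Phi|_H,R_T^H\theta\rangle\ne0$ for some $(T,\theta)$. Then $\theta$ has $\ell$-power order, so $R_T^H\theta$ and $R_T^H1$ agree on $\ell$-regular elements. Hence $\langle\Phi|_H,R_T^H1\rangle\ne0$, and Brauer reciprocity concludes.
\end{proof}

\begin{Lem}\label{torus}
If $\chi$ occurs in $R_T^H1$ and $t$ is a rational $\ell$-element of the dual torus, then the block of $\chi$ meets the Lusztig series of $t$.
\end{Lem}

\begin{proof}
Let $\Psi$ be the sum of the $R_T^H\theta$ over all $\theta$ of $\ell$-power order. It vanishes off the $\ell$-regular elements, and on them it equals $|T|_\ell R_T^H\hat t$. As $\langle\chi,\Psi\rangle=\langle\chi,R_T^H1\rangle\ne0$, block orthogonality shows that $R_T^H\hat t$ has a constituent in the block of $\chi$.
\end{proof}

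\begin{Lem}\label{pull}
Let $\varphi:M\to\widetilde H$ be a homomorphism of finite groups with subnormal image $N$. Let $\chi_1,\chi_2$ be characters of $\widetilde H$ with irreducible pullbacks.
\begin{enumerate}
\item If $\chi_1\equiv\chi_2$, then $\varphi^*\chi_1\equiv\varphi^*\chi_2$.
\item Suppose that the $\chi_i$ extend unipotent characters of $H$, that $N$ contains the unipotent elements of $H$, that $NH=\widetilde H$, and that $\ker\varphi$ is abelian with $\ell$-part central in $M$. Then the converse holds.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) is clear for inflation and for restriction to a normal subgroup, hence in general.

In (2), dividing by a normal $\ell'$-subgroup or by a central $\ell$-subgroup does not separate characters of a block \cite[Ch.~9]{Nav}. So we may take $M=N$. Choose a subnormal chain $N=N_0\lhd N_1\lhd\dots\lhd\widetilde H$; its quotients are abelian. Suppose that $\chi_1\equiv\chi_2$ on $N_i$. Then $\chi_1\equiv\eta\chi_2$ on $N_{i+1}$, for some character $\eta$ of
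\[N_{i+1}/N_i=(N_{i+1}\cap H)/(N_i\cap H).\]
Restrict to $N_{i+1}\cap H$ and go up to $H$. We get $\chi_1\equiv\eta'\chi_2$ on $H$, for some extension $\eta'$ of $\eta$. Being trivial on unipotent elements, $\eta'$ corresponds to a central element $z$ of the dual group, and $\eta'\chi_2$ lies in the series of $z$. By Brou\'e--Michel, $z$ is an $\ell$-element. So $\eta$ has $\ell$-power order, and $\chi_1\equiv\chi_2$ on $N_{i+1}$.
\end{proof}

In particular the partition of the unipotent characters of $H$ into blocks depends only on the adjoint group. So linkage is the same for $G$ and for $G_\ad=\prod G_i$, where it is a product relation.

\subsection{Gluing}

Let $A\subset\Omega$ be a finite subgroup. Let $\cU^A$ be the set of pairs $(\sigma,\chi)$, with $\sigma\le C$ and $\chi$ a unipotent character of $\Gb^A_\sigma$. Its \emph{classes} are those of the equivalence relation generated by:
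\begin{itemize}
\item[(B)] $(\sigma,\chi)\sim(\sigma,\chi')$ if $\chi\equiv\chi'$;
\item[(H)] $(\sigma,\chi)\sim(\tau,\chi')$ if $\tau\le\sigma$ and $\chi$ occurs in $\chi'|_{K_\sigma^A}$;
\item[(C)] conjugation by $N(C)$.
\end{itemize}

\begin{Pro}\label{glue}
There is an $X$-equivariant bijection between the classes of $\cU^A$ and the $A^\perp$-orbits of unipotent $\ell$-blocks of $G$.
\end{Pro}

\begin{proof}
We match $A^\perp$-invariant central idempotents $e$ of $\Rep^1_{\Zl}(G)$ with unions of classes.

Let $e$ be given, and write $K_\sigma=K_\sigma^{\Omega_\tor}$. An irreducible representation $\chi$ of $K_\sigma/G_\sigma^+$ is a summand of $\ind_{K_\rho}^{K_\sigma}\pi$, for some $\rho\ge\sigma$ and some irreducible $\pi$ with cuspidal restriction to $\Gb_\rho$. The pair $(K_\rho,\pi)$ is a type for a single Bernstein block \cite[\S4]{Mor}. So $e$ acts on $\ind_{K_\sigma}^G\chi$ by $0$ or $1$. Therefore $f_\sigma=e\,e_\sigma^+$ is a central idempotent of $\Zl[K_\sigma/G_\sigma^+]$. It is $A^\perp$-invariant, hence supported on $K^A_\sigma$. By Lemma \ref{simple} it is a sum of unipotent blocks of $\Gb^A_\sigma$. The pairs $(\sigma,\chi)\in\cU^A$ with $\chi(f_\sigma)\ne0$ form a union of classes, which determines the $f_\sigma$ and hence $e$.

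Conversely, take a union of classes, and let $f_\sigma$ be the sum of the blocks of $\Gb_\sigma^A$ which meet it. By (C) this extends to a $G$-equivariant family indexed by all facets. Put $f'_\sigma=e_\sigma^+-f_\sigma$.

Let $\tau\le\sigma\le C$, and let $B$ and $b$ be blocks of $\Gb_\tau^A$ and $\Gb_\sigma^A$ with $Bb\ne0$. Harish-Chandra induction respects Lusztig series, so if one of them is unipotent then both are. Assume this. The exact functor $B\ind_{K^A_\sigma}^{K^A_\tau}$ is non-zero on some simple module of $b$. By Lemma \ref{simple} it is non-zero on a unipotent character of $b$. Thus $B$ and $b$ are joined by (H). It follows that $f_\tau f'_\sigma=f_\sigma f'_\tau=0$ for all incident facets.

We now argue as in \cite{Dat,Lan1}. Given points $x,y$ of the building, subdivide the segment as $x=z_0,z_1,\dots,z_n=y$, with consecutive points in incident facets. The Iwahori factorisation gives $G^+_{z_1}\subset G_x^+G_y^+$. Hence
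\[f_xf'_y=f_xe^+_{z_1}f'_y=f_xf_{z_1}f'_y,\]
and this is zero by induction on $n$. Likewise $f'_xf_y=0$. By equivariance there is no non-zero morphism, in either direction, between the projective modules generated by the $f_x$ and those generated by the $f'_y$. Together these modules generate the depth zero category, which therefore splits. The resulting idempotent satisfies $e\,e_\sigma^+=f_\sigma$.
\end{proof}

By Harish-Chandra theory and \cite[Remark 4.1.1]{Lan}, the classes of (H) alone in $\cU^{\{1\}}$ correspond to the types. We say that an element of $\cU^A$ lies \emph{over} $\cC$ if the types below it belong to $\Omega\cdot\cC$.

\begin{Cor}\label{orbits}
Theorem \ref{B}(1) holds. The stabiliser in $X$ of a block over $\cC$ is the annihilator of a finite $\ell'$-subgroup of $\Omega$, which from now on we denote by $\Omega[\cC]$. A finite subgroup $A$ lies in $\Omega[\cC]$ if and only if $\widehat A$ acts freely on the classes of $\cU^A$ over $\cC$. In that case $A\subset\Omega_\cC$, every $(\sigma,\chi)\in\cU^{\{1\}}$ over $\cC$ extends to $\Gb_\sigma^A$, and each class over $\cC$ contains exactly one extension.
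\end{Cor}

\begin{proof}
The first claim is Proposition \ref{glue} for $A=1$. The case $A=\Omega_\tor$ shows that $X$ acts through the dual of $\Omega_\tor$, and characters of $\ell$-power order act trivially by (B). For general $A$, the classes over $\cC$ form a torsor under the dual of $A\cap\Omega[\cC]$. Finally, if a character of $\Gb^A_\sigma$ has trivial stabiliser in $\widehat A$, then $A\subset\Omega_\sigma$ and its restriction to $\Gb_\sigma$ is irreducible.
\end{proof}

\section{Invariants of blocks of finite reductive groups}\label{sfinite}

All groups in this section are finite or defined over a finite field. We construct two invariants which are compatible both with blocks and with Harish-Chandra induction. We then make one computation in type ${}^2E_6$.

\subsection{The eigenvalue of Frobenius}

Let $H$ be normal in $\widetilde H$, with cyclic quotient generated by $\beta$. Assume that the conjugation action extends to an action of $\widetilde H$ on $\bH$ by algebraic automorphisms commuting with $\Fr$. Assume also that, for a lift $\dot\beta$, the map $\Fr_0=\dot\beta^{-1}\circ\Fr$ is the Frobenius of a \emph{split} $\mathbb F_q$-structure. Let $\beta'$ be the $\ell'$-part of $\beta$, and let $H^\flat$ be the preimage of $\gen{\beta'}$.

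\begin{The}\label{frob}
There is a canonical map $a$ from the unipotent characters of $H^\flat$ to $k^\times/\gen q$ with the following properties.
\begin{enumerate}
\item It is constant on blocks.
\item We have $a(\psi\chi)=\psi(\beta')a(\chi)$ for each character $\psi$ of $\gen{\beta'}$.
\item It is preserved by Harish-Chandra induction from any parabolic subgroup stable under $\Fr$ and $\dot\beta$.
\end{enumerate}
\end{The}

As in \cite[\S3]{Lus78}, the proof studies a product of two Deligne--Lusztig varieties. Counting points is not enough with coefficients in $k$, so we use a stratification instead. For the relation between eigenvalues and blocks in the Coxeter case, see \cite{Dud}.

\begin{proof}
Let $\mathbf s=(s_1,\dots,s_r)$ be a sequence of simple reflections, with $r$ at most the number of positive roots. Let $Z_{\mathbf s}$ be the variety of sequences $(B_0,\dots,B_r)$ of Borel subgroups such that $B_{i-1}$ and $B_i$ are equal or in position $s_i$, and $B_r=\Fr B_0$. It is smooth and projective of dimension $r$ \cite[\S9]{DL}. Put $K_{\mathbf s}=R\Gamma(Z_{\mathbf s},k)$.

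The pairs $(g,n)\in\widetilde H\times\mathbb Z$ with $gH=\beta^n$ act on the \'etale site of $Z_{\mathbf s}$ by $g\circ\Fr^{-n}$. They form a group $H\rtimes\mathbb Z$, in which $(\dot\beta,1)$ acts on cohomology as the geometric Frobenius of the split structure. The action therefore extends to $H\rtimes\widehat{\mathbb Z}$. Let $\Pi$ be the subgroup where the $\ell$-adic component of $n$ vanishes, and let $\gamma\in\Pi/H$ be the $\ell'$-part of $1$. In characteristic $\ell$, the element $\gamma$ has the same eigenvalues as $\Fr_0$. The first projection maps $\Pi$ onto $H^\flat$, with central pro-$\ell'$ kernel. After dividing by a small open subgroup of this kernel, we may assume that $\Pi$ is finite and that all $K_{\mathbf s}$ lie in $D^b(k\Pi)$.

We call a Frobenius module \emph{Tate} if its eigenvalues lie in $\gen q$. Put $Y=Z_{\mathbf s}\times Z_{\mathbf s'}$ and $E=(\bH\times Y)/H$.

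\emph{Step 1: $H^*(E,k)$ is Tate.} Send $(h,B_\bullet,B'_\bullet)$ to $(h\Fr(h)^{-1},{}^hB_\bullet,{}^hB'_\bullet)$. By Lang's theorem this identifies $E$ with the variety of triples $(g,B_\bullet,B'_\bullet)$, where the galleries are as above but end with
\[B_r={}^g\Fr B_0,\qquad B'_{r'}={}^g\Fr B'_0.\]
Stratify $E$ by the relative positions of all pairs $(B_i,B'_0)$ and $(B_r,B'_j)$. The strata are $\Fr_0$-stable. A non-empty stratum is built by the following successive choices.
\begin{itemize}
\item The pair $(B_0,B_0')$ runs through a variety paved by affine spaces.
\item Each $B_i$ in turn, and then each $B'_j$, runs through a point or an affine line.
\item The element $g$ runs through a torsor under $\Fr B_0\cap\Fr B'_0$. This is an affine bundle over a torsor under a split torus.
\end{itemize}
At each fibration the higher direct images with compact support are sums of Tate twists of the constant sheaf. So $H^*_c(E,k)$ is Tate. As $E$ is smooth, so is $H^*(E,k)$.

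\emph{Step 2: $H^*(H,K_{\mathbf s}\otimes K_{\mathbf s'})$ is Tate.} Since $\bH$ is connected, $H$ acts trivially on $H^*(\bH,k)$. We get a Frobenius-equivariant spectral sequence
\[H^i(H,K_{\mathbf s}\otimes K_{\mathbf s'})\otimes H^j(\bH,k)\Longrightarrow H^{i+j}(E,k).\]
The second factor is Tate, by the Bruhat decomposition. Suppose that the first has an eigenvalue outside $\gen q$, and take $i$ minimal with this property. That eigenvalue survives in position $(i,0)$, which contradicts Step 1.

\emph{Step 3: orthogonality.} For $c\in k^\times/\gen q$, let $\mathcal D_c$ be the thick subcategory of $D^b(k\Pi)$ generated by the $K_{\mathbf s}\otimes\psi$, where $\psi$ is a character of $\Pi/H$ with $\psi(\gamma)\in c$. Poincar\'e duality gives $K_{\mathbf s}^\vee=K_{\mathbf s}(r)[2r]$. Morphisms over $\Pi$ are the $\gamma$-invariant morphisms over $H$. So Step 2 shows that $\Hom(\mathcal D_c,\mathcal D_{c'})=0$ for $c\ne c'$. In particular $\mathcal D=\bigoplus\mathcal D_c$ is thick.

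\emph{Step 4: generation.} Let $Y_w\to X_w$ be the Deligne--Lusztig torsor under the finite torus $T_w$. By \cite[Thms.~A and A$'$]{BR}, the perfect complexes over the unipotent blocks of $kH$ are generated by the summands of the $R\Gamma_c(Y_w,k)$ cut out by the principal blocks of the $T_w$. Such a summand is an iterated extension of copies of
\[R\Gamma_c(Y_w,k)\otimes^L_{kT_w}k=R\Gamma_c(X_w,k).\]
For a reduced word $\mathbf s$ of $w$, the complement of $X_w$ in $Z_{\mathbf s}$ is a normal crossing divisor, whose closed strata are the varieties of the subwords. Hence the unipotent projective $kH$-modules lie in the thick subcategory generated by the $K_{\mathbf s}$. Now $\ind_H^\Pi K_{\mathbf s}=\bigoplus_\psi K_{\mathbf s}\otimes\psi$. So $\mathcal D$ contains all projective modules of the unipotent blocks of $\Pi$.

\emph{Conclusion.} Each indecomposable projective module of these blocks lies in a single $\mathcal D_c$. By Step 3, $c$ depends only on the block; we call it $a$. This gives (1) and (2).

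A unipotent block which occurs in some $H^*(Z_{\mathbf s},k)$ has $a=1$, because one of its projective modules maps non-trivially to a shift of $K_{\mathbf s}$. Thus $a=1$ on the constituents of $H^*(Z_{\mathbf s},\Ql)$. Every unipotent character of $\Pi$ is a twist of such a constituent, so $a$ is canonical. Finally, if $\mathbf s$ belongs to a Levi subgroup $\mathbf L$, then $Z_{\mathbf s}$ is induced from the corresponding variety of $\mathbf L$, compatibly with $\Fr_0$. This gives (3).
\end{proof}

\begin{Cor}\label{eigen}
Suppose that $\Fr^\delta$ is split. For a unipotent character $\chi$ of $H$, let $\lambda_\chi$ be an eigenvalue of $\Fr^\delta$ on the $\chi$-part of some $H^i_c(X_w,\Ql)$. For every $\ell\neq p$, the class of $\lambda_\chi$ in $k^\times/\gen{q^\delta}$ is constant on blocks and on Harish-Chandra series.
\end{Cor}

\begin{proof}
Take $\widetilde H=H\rtimes\mathbb Z/\delta$, with $\beta$ acting by the pinned automorphism which defines $\Fr$. The eigenvalue $\lambda_\chi$ also occurs on the $\chi$-part of some $H^*(Z_{\mathbf s},\Ql)$. So there is a character $\hat\chi$ of $\Pi$ over $\chi$, with $a(\hat\chi)=1$, on which the central $\ell'$-element $(1,\delta\gamma)$ acts by a scalar congruent to $\lambda_\chi$.

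If $\chi_1\equiv\chi_2$, then $\hat\chi_1\equiv\psi\hat\chi_2$ for some $\psi$. Then $\psi(\gamma)\in\gen q$, and $\lambda_{\chi_1}=\psi(\gamma)^\delta\lambda_{\chi_2}$ in $k$. The claim on series follows from the induction of varieties used above.
\end{proof}

\subsection{A sign for even orthogonal groups}

Suppose that $\ell$ is odd, and let $Q$ be a power of $p$ of odd order modulo $\ell$. We write $\SO$ for the identity component of $\Or$, also when $p=2$, and $\sgn$ for the non-trivial character of $\Or/\SO$.

For $s\geq1$, let $V_0$ be the quadratic space of dimension $2s^2$ over $\mathbb F_Q$ such that $\SO(V_0)$ has a cuspidal unipotent character $\pi$. Fix an extension $\tilde\pi$ to $\Or(V_0)$. It is invariant under similitudes, since it comes from $\mathrm{PGO}(V_0)$.

Let $V$ be the sum of $V_0$ and $m$ hyperbolic planes. The normaliser of $\GL_1^m\times\Or(V_0)$ acts on $\Or(V_0)$ by inner automorphisms. By the Mackey formula, the representations of $\Or(V)$ parabolically induced from $1\otimes\tilde\pi$ and from $1\otimes\sgn\,\tilde\pi$ are disjoint. We put $\varepsilon=1$ on the constituents of the first and $\varepsilon=-1$ on those of the second. This defines $\varepsilon$ on all characters over the series of $\pi$, and $\varepsilon(\sgn\,\chi)=-\varepsilon(\chi)$. By transitivity, if $\alpha\otimes\chi'$ occurs in the Harish-Chandra restriction of $\chi$ to $\GL_j\times\Or(V')$, then $\varepsilon(\chi')=\varepsilon(\chi)$.

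\begin{Pro}\label{sign}
If $\chi_1$ and $\chi_2$ lie over the series of $\pi$ and $\chi_1\equiv\chi_2$, then $\varepsilon(\chi_1)=\varepsilon(\chi_2)$.
\end{Pro}

\begin{proof}
We use induction on $\dim V$, and may assume that the block has positive defect. Take $u\neq1$ in the centre of a defect group. By Brauer's theorem on major subsections \cite[\S4]{Bra}, the centraliser $C(u)$ has a block $b$ with the following property: every character of our block has a non-zero generalised decomposition number at some Brauer character of $b$.

As $Q$ has odd order modulo every power of $\ell$, no eigenvalue $\zeta\ne1$ of $u$ is Galois conjugate to $\zeta^{-1}$. So $V=(W\oplus W')\perp V^u$, where $W$ and $W'$ are $u$-stable, totally isotropic, and without common eigenvalue. Thus $C(u)=C_{\GL(W)}(u)\times\Or(V^u)$ lies in the Levi subgroup $M=\GL(W)\times\Or(V^u)$. Write $b=b_1\otimes b_2$ accordingly.

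For $\ell$-regular $g\in C(u)$, the element $ug$ has no non-trivial fixed point on the unipotent radical $U$. So $ugU$ is a single $U$-conjugacy class, and $\chi_i(ug)=({}^*R_M\chi_i)(ug)$. By linear independence of Brauer characters, ${}^*R_M\chi_i$ has a constituent $\alpha_i\otimes\chi_i'$ with $\chi'_i$ in $b_2$. The induction hypothesis applies to $\chi'_1$ and $\chi'_2$.
\end{proof}

\subsection{A computation in type ${}^2E_6$}

\begin{Pro}\label{twelve}
Let $H$ be adjoint of type ${}^2E_6$, let $\tau$ be its graph automorphism, and suppose that $d=12$. Let $\sgn$ be the non-trivial character of $\gen\tau$. The permutation character of $H\rtimes\gen\tau$ on the Borel subgroups of $H$ has a constituent $\tilde\chi$ with $\sgn\,\tilde\chi\equiv1$.
\end{Pro}

\begin{proof}
The Hecke algebra has type $F_4$, with generators $T_1,T_2$ of parameter $q$ and $T_3,T_4$ of parameter $q^2$. Consider its two-dimensional module on which $T_3=T_4=q^2$, while $T_1,T_2$ act by the reflection representation of type $A_2$. The corresponding character $\chi$ has degree $q\Phi_8\Phi_{18}$ \cite[\S13.9]{Car}. This is prime to $\Phi_{12}$, and a Sylow $\Phi_{12}$-torus has a torus as centraliser. So $\chi$ is in the principal block \cite{BMM,CE94}.

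We use the geometry of the building of $H$ \cite[10.13]{Ti74}. Its \emph{points} are the parabolic subgroups of type $\{2,3,4\}$, and its \emph{symplecta} are those of type $\{1,2,3\}$. A symplecton is an elliptic quadric in $\mathbb P^7$, and is determined by any two of its non-collinear points.

The character $\chi$ occurs once in the permutation character on points, which provides the extension $\tilde\chi$. The quotient $\tilde\chi(\tau)/\chi(1)$ is the average of the spherical function $\phi(x,\tau x)$ over all points $x$. Two non-collinear points of a symplecton are in position $s_1s_2s_3s_2s_1$, of index $q^6$. On our module,
\[T_2^2\cdot T_1T_2^2T_1=(T_1T_2)^3=q^3.\]
So $T_1T_2T_3T_2T_1$ acts by $q^3$ on the line where $T_2=q$. Hence $\phi=q^{-3}$ on such pairs.

Put $N=(q^{12}-1)(q^4+1)/(q-1)$. There are $N(q^6-q^3+1)$ points. As $C_H(\tau)=F_4(q)$, the automorphism $\tau$ fixes $N$ points and $N$ symplecta. It acts on a fixed symplecton as a reflection. There it moves $q^6-q^3$ points, each to a non-collinear point. This accounts for all the points of the building, so
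\[\frac{\tilde\chi(\tau)}{\chi(1)}=\frac{1+(q^6-q^3)q^{-3}}{q^6-q^3+1}=\frac{q^3}{q^6-q^3+1}.\]
Since $q^6=-1$ in $k$, this reduces to $-1$. The class of $\tau$ has size $q^{12}(q^5+1)(q^9+1)$, which is prime to $\ell$. So $\tilde\chi$ is not in the principal block, and the other extension of $\chi$ is.
\end{proof}

\section{Linkage classes}\label{slink}

Throughout this section $G$ is adjoint and absolutely simple, and we prove Theorem \ref{A}.

Let $\Delta$ be the affine Coxeter diagram of $G$ over $F^{\mathrm{ur}}$. The faces of $C$ correspond to the proper $\Fr$-stable subsets of $\Delta$, which are the diagrams of the reductive quotients \cite{Ti79}. We say that $G$ is of \emph{inner type $A$} if $\Delta=\widetilde A_n$ and $\Fr$ is a rotation; then there is a single type. We say that $G$ is \emph{exceptional} if $\Delta$ is exceptional, or is $\widetilde D_4$ with $\Fr$ of order $3$. Otherwise $G$ is \emph{classical}. In every case, a type of defect zero is alone in its class.

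\subsection{Classical groups}

The relative diagram has two ends, and each end carries a family of finite classical groups. There are three cases. For $\widetilde D_4$, we group the extremal nodes into two forks in an $\Fr$-stable way.
\begin{itemize}
\item[(I)] $\Delta$ is $\widetilde B_n$, $\widetilde C_n$ or $\widetilde D_n$, and $\Fr$ preserves each end. Put $\nu=1$. An unforked end has type $BC$. A forked end has type $D^+$ or $D^-$, according as $\Fr$ fixes or flips the fork.
\item[(II)] $\Delta=\widetilde A_{n-1}$ with $n\geq3$, and $\Fr$ is a reflection. Put $\nu=2$. Both ends have type $U$.
\item[(III)] $\Delta$ is $\widetilde C_n$ or $\widetilde D_n$, and $\Fr$ exchanges its ends. Put $\nu=2$. The first end of the relative diagram has type $BC$ or $D^\pm$, and the second has type $U$.
\end{itemize}
The groups of type $BC$ and $D^\pm$ are over $\mathbb F_{q^\nu}$. Those of type $U$ are the unitary groups $U_b(q)$, where the parity of $b$ depends only on the end. Each reductive quotient is isogenous to the product of one group from each end and of groups $\GL_j(q^\nu)$, divided by $U_1$ in case (II).

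The cuspidal unipotent characters at an end are indexed by an integer $s\ge0$, as in the table. For odd $\ell$ we call the end \emph{unitary} under the condition shown, and \emph{linear} otherwise.
\[
\begin{array}{c|c|c|c|c}
\text{end}&s&n(s)&c(s)&\text{unitary if}\\\hline
BC&\text{any}&\nu s(s+1)&2\nu s&q^\nu\text{ has even order mod }\ell\\
D^+,\ D^-&\text{even, odd}&\nu s^2&\nu(2s-1)&q^\nu\text{ has even order mod }\ell\\
U&n(s)\equiv b\ (2)&s(s+1)/2&2s-1&d\equiv2\pmod4
\end{array}
\]
A type $(\sigma,\pi)$ has parameters $(s,s')$ with $n=n(s)+n(s')+\nu m$, where $m=\dim\sigma$. They determine the type, except that there are two types when $m=0$ and a $D^+$ end has parameter $0$. An end is \emph{active} for the type if it is unitary and
\begin{equation}\label{active}
d/2\le\nu m+c(s).
\end{equation}

The next lemma is Lanard's computation \cite[\S\S3.3--3.4]{Lan} in our notation. We recall the argument.

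\begin{Lem}\label{oneend}
Let $\ell$ be odd. In a group of one end, consider the Harish-Chandra series of parameter $s$ and relative rank $m$.
\begin{enumerate}
\item If the end is linear, no block meets this series and another unipotent series. The series has positive defect only if $m$ is at least the order of $q^\nu$ modulo $\ell$.
\item If the end is unitary, the series has positive defect if and only if \eqref{active} holds. It is then linked to the series of smallest parameter.
\end{enumerate}
\end{Lem}

\begin{proof}
Blocks are given by cores and cocores of symbols and partitions \cite{BMM,CE94}. At a linear end, removing the relevant hooks preserves the cuspidal support and lowers $m$ by the order of $q^\nu$. This gives (1).

For a unitary end of type $BC$ or $D^\pm$, put $e=d/(2\nu)$. The symbols of the series have defect $j=2s+1$ or $j=2s$, and their cohooks have length at most $x=j-1+m$. All lengths up to $x$ occur in $(\{0,\dots,j-2,x\},\emptyset)$, or in $(\{m\},\{0\})$ if $j=0$. The condition $e\le x$ is \eqref{active}. If it holds and $s$ is not minimal, then $j\ge3$. Move $x$ to $x-e$ in the other row. Then move some $v\in\{0,1\}$ to $v+e\ne x-e$ in that row. The $e$-cocore is unchanged, and the defect becomes $|j-4|<j$. Now iterate.

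For type $U$, put $e=d/2$, which is odd. The longest odd hook in the series has length $x=2s-1+2m$, and all smaller odd lengths occur. If $e\le x$ and $s\geq2$, take the $\beta$-set $\mathbb Z_{<0}\cup\{1,3,\dots,2s-3,x\}$. Move $x$ to $x-e$, and some $v\in\{-1,1\}$ to $v+e\neq x-e$. The $e$-core is unchanged, and $s$ becomes $\max(s-4,3-s)<s$.
\end{proof}

\begin{Pro}\label{classical}
Theorem \ref{A} holds for classical $G$. Moreover, let $\ell$ be odd and let $f$ be the order of $q^\nu$ modulo $\ell$. If both ends are linear, a type has positive defect if and only if $m\ge f$. Otherwise it has positive defect if and only if it has an active end.
\end{Pro}

\begin{proof}
For $\ell=2$ each reductive quotient has a single unipotent block \cite[Thm.~21.14]{CE04}. So all types are linked, as claimed. Let $\ell$ be odd.

At the faces of $\sigma$, the rank $m$ is distributed in all possible ways among the two ends and the factors $\GL_j(q^\nu)$. By Lemma \ref{oneend}, the type has positive defect if and only if an end is active or $m\ge f$. The division by $U_1$ in case (II) matters only for $d=2$, and then every type has both positive defect and an active end.

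If $m\ge f$, every unitary end is active. Indeed, for $BC$ and $D^\pm$ we have $f\geq 2$ and $\nu m+c(s)\ge\nu(f-1)\ge\nu f/2=d/2$. For $U$ we have $2m+c(s)\ge2f-1\ge f=d/2$. This proves the criterion.

By Lemma \ref{oneend}(1), linkage preserves the residue. Conversely, take a type of positive defect. If both ends are linear, then $m\ge1$ and the residue determines the type. Otherwise, Lemma \ref{oneend}(2) links it to a type whose parameter $s_0$ at an active end is minimal. That end is still active, and $c(s_0)\le1$. In cases (I) and (II) the other end is unitary too, and $c(s')\ge2$ unless $s'$ is minimal. So the type is linked to the Iwahori type. In case (III) exactly one end is unitary, and the type we have reached is determined by its residue.
\end{proof}

\subsection{Exceptional groups}\label{sexc}

Let $e$ be the order of $q$ modulo $\ell$, or modulo $4$ if $\ell=2$. We use the following theorem of Enguehard, valid for all $\ell\neq p$ (\cite[Thms.~A and A.bis]{En}; see also \cite[\S2]{KM}).
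\begin{itemize}
\item[(E0)] Each unipotent $e$-Harish-Chandra series lies in one block. Each unipotent block contains the series of an $e$-cuspidal pair $(\mathbf L,\lambda)$ with $\lambda$ of central defect.
\end{itemize}
An \emph{$(e,1)$-series} is a minimal non-empty set which is a union of Harish-Chandra series and also a union of $e$-series. For a finite simple adjoint group of exceptional type, we need two facts from \cite[Table 1]{Lan}, which is derived from \cite{BMM}.
\begin{itemize}
\item[(E1)] A cuspidal unipotent character which is not $e$-cuspidal shares its $(e,1)$-series with a non-cuspidal character.
\item[(E2)] Let $\Phi_e$ divide the order polynomial. The $(e,1)$-series of the trivial character contains the non-cuspidal series $B_2$ and $D_4$ if $2\mid e$, the non-cuspidal series $E_6[\theta^{\pm1}]$ if $3\mid e$, and the non-cuspidal series $E_7[\pm\xi]$ and ${}^2A_5$ if $e\equiv2\pmod4$. The only exception is $B_2$ in $F_4$, for $e=8$.
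\end{itemize}
For $F_4$, one can also see (E1) directly: the characters in question have degree prime to $\Phi_e$, so they lie in the $e$-series of the trivial character. Degrees are taken from \cite[\S13.9]{Car} and eigenvalues from \cite{Lus76,GM}.

We write ${}^3E_6$ and ${}^2E_7$ for the non-split inner forms of $E_6$ and $E_7$. Each has a vertex $x$ which is a face of the facet of every type. The group $\Gb_x$ has type ${}^3D_4$ with a central torus of order $\Phi_3(q)$, respectively type ${}^2E_6$ with a central torus of order $\Phi_2(q)$. The types whose facet is a vertex live at $x$. For the other exceptional groups, such \emph{vertex types} live on quasi-simple exceptional groups. The remaining types are as follows, each occurring at most once for a given $G$. Here $\theta$ is a primitive cube root of unity.
\[
\begin{array}{c|c|l}
\pi&\lambda_\pi\bmod q^{\delta\mathbb Z}&\text{the residue is trivial if and only if}\\\hline
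1&1&\text{(always)}\\
B_2,\ D_4&-1&\ell=2\text{ or }2\mid d\\
E_6[\theta^{\pm1}]&\theta^{\pm1}&\ell=3\text{ or }3\mid d\\
E_7[\pm\xi]&\pm\sqrt{-q}&\ell=2\text{ or }d\equiv2\pmod4\\
{}^2A_5&-q&\ell=2\text{ or }d\equiv2\pmod4
\end{array}
\]
For $\chi$ in a series of $E_7[\pm\xi]$ or of ${}^2A_5$, the quotient $|\Gb_\tau|/\chi(1)$ involves only $2$, $q$, $\Phi_1$, and the $\Phi_j$ with $j\equiv2\pmod4$. Hence
\begin{equation}\label{four}
E_7[\pm\xi]\text{ and }{}^2A_5\text{ have defect zero when }4\mid d.
\end{equation}

\begin{proof}[Proof of Theorem \ref{A} for exceptional $G$]
Linkage preserves the residue by Corollary \ref{eigen}. We prove the converse in four steps.

\emph{Step 1. In a finite simple adjoint exceptional group, a cuspidal unipotent character of positive defect is linked to a non-cuspidal series.} By (E0) its block contains a character which is not $e$-cuspidal. Apply (E1), and (E0) again.

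\emph{Step 2. A non-vertex type of positive defect and trivial residue is linked to the Iwahori type.} We use induction on the semisimple rank of $\Gb_\sigma$. If $\ell=2$ and $\pi$ is $B_2$, $D_4$ or ${}^2A_5$, then $\pi\equiv1$. If $\ell=2$ and $\pi=E_7[\pm\xi]$, or if $\ell=3$ and $\pi=E_6[\theta^{\pm1}]$, then $\pi$ has positive defect in the adjoint group. Step 1 links it to a smaller type, and induction applies.

In the other cases $\ell$ is odd and $d$ satisfies the condition in the table. Let $H$ be the largest exceptional group involved in a reductive quotient. Since the defect is positive, $\ell$ divides the order of a reductive quotient. Inspection of $\Delta$ shows that $\Phi_d$ then divides the order polynomial of $H$, unless $G={}^2E_7$ and $d=14$. So (E2) settles all cases but two. For $B_2$ with $d=8$, apply Lemma \ref{oneend} at the vertex of type $B_4$ or $C_4$, where \eqref{active} reads $4\le2+2$. For ${}^2A_5$ with $d=14$, apply it at the vertex of type ${}^2A_7$, where \eqref{active} reads $7\le2+5$.

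\emph{Step 3. Two distinct non-vertex types of positive defect cannot share a non-trivial residue.} We may assume that $\delta=1$, so that the ratio of their eigenvalues lies in $\gen q$. For two of $-1,\theta,\theta^{-1}$, this forces both residues to be trivial. For one of these and $\pm\sqrt{-q}$, taking sixth powers gives $-q^3\in\gen{q^6}$. Then $-1$ is an odd power of $q$, and the residue is again trivial. For $\sqrt{-q}$ and $-\sqrt{-q}$, a common non-trivial residue forces $4\mid d$, which \eqref{four} excludes.

\emph{Step 4. Vertex types.} If $\pi$ has positive defect in the adjoint quotient of $\Gb_\sigma$, Step 1 reduces us to non-vertex types. Otherwise the type is alone in its class. If it nevertheless has positive defect, then $\ell$ divides the order of the central torus at $x$. By the degrees there are two possibilities. In ${}^3E_6$, we have $\pi={}^3D_4[-1]$ and $\ell\mid\Phi_3(q)$. In ${}^2E_7$, we have $\pi={}^2E_6[\theta^{\pm1}]$, $\ell\mid q+1$ and $\ell\ne3$. In both cases $q^\delta=1$ in $k$. The residues are $-1$ and $\theta^{\pm1}$ respectively, and all the other types have trivial residue. So no other type shares the residue of $\pi$.
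\end{proof}

\section{Blocks over $\Zl$}\label{sblocks}

It remains to compute the group $\Omega[\cC]$ of Corollary \ref{orbits}. We bound it from below and from above when $G$ is adjoint and absolutely simple, and pass to general groups in \S\ref{sgen}.

\subsection{Separating the twists}

The group $\Omega$ acts faithfully on $\Delta$. Write $\beta$ for the element of $\Omega$ which acts like $\Fr$, if there is one. It fixes $C$ pointwise. For classical $G$ with diagram $\widetilde B_n$ or $\widetilde D_n$, write $\omega_0$ for the element which flips every fork. It fixes the facet of a type pointwise if and only if the parameter at each forked end is non-zero.

Let $(\sigma,\pi)$ be a type. The diagrams in \cite{Ti79} give the following.
\begin{itemize}
\item In inner type $A$, in ${}^3E_6$ and in ${}^2E_7$, we have $\Omega_\sigma=\gen\beta$. For the other exceptional groups $\Omega_\sigma=1$.
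\item In cases (I) and (II), the elements of $\Omega$ other than $1$ and $\omega_0$ exchange the two ends. They can lie in $\Omega_\sigma$ only if $\sigma$ is a vertex.
\item In case (III), $\Omega$ is generated by those of $\beta$ and $\omega_0$ which exist.
\end{itemize}

\begin{Lem}\label{beta}
If $\beta$ exists and $\beta'$ is its $\ell'$-part, then $\beta'^d\in\Omega[\cC]$ for every $\cC$.
\end{Lem}

\begin{proof}
The map $\dot\beta^{-1}\Fr$ acts trivially on $\Delta$, so it is a split Frobenius on each reductive quotient. Thus Theorem \ref{frob} applies to $\Gb_\sigma^{\gen\beta}$. It gives a function $a$ on $\cU^{\gen{\beta'}}$ which is invariant under (B) and (H), and under (C) because it is canonical. If $\psi\in X$ fixes a block, then $\psi(\beta')\in\gen q$ in $k$. Hence $\psi(\beta'^d)=1$.
\end{proof}

\begin{Lem}\label{omega}
Suppose that $\ell$ is odd, that the forked ends are linear, and that $\omega_0\in\Omega_\cC$. Then $\omega_0\in\Omega[\cC]$.
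\end{Lem}

\begin{proof}
Put $A=\gen{\omega_0}$, and let $\tau$ carry a character over $\cC$. Let $\mathbf D$ be the product of the connected normal subgroups of the reductive quotient at $\tau$ attached to the forked ends. They are isogenous to groups $\SO(V_i)$ over $\mathbb F_{q^\nu}$, with $\dim V_i\ge2$. A lift of $\omega_0$ acts on each of them like an element of $\Or(V_i)\smallsetminus\SO(V_i)$. It acts by an inner automorphism on the adjoint group $L$ of the other factors. Conjugation thus gives a homomorphism
\[\varphi:\Gb^A_\tau\longrightarrow L\times\prod\mathrm{PGO}(V_i),\]
where $\mathrm{PGO}(V_i)$ is replaced by $\Or/\SO$ if $\dim V_i=2$. Every unipotent character over $\cC$ is the pullback of a product $\chi_L\otimes\bigotimes\chi_i$. The $\chi_i$ are unique up to twisting an even number of them by $\sgn$. So $\prod\varepsilon(\chi_i)$ is well defined. It is invariant under (H) and (C), and changes sign under the non-trivial character of $A$.

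For (B), let $\widetilde H$ be the subgroup of the target on which the characters $\sgn$ of all the factors agree. We check that Lemma \ref{pull}(2) applies. Modulo the subgroup generated by the unipotent elements of the identity component, $\widetilde H$ is the product of a $2$-group and an abelian group. So the image of $\varphi$ is subnormal. If $z$ is an $\ell$-element of $\ker\varphi$, then $z^{-1}\omega_0(z)$ is an $\ell$-element of $Z(\mathbf D)^\Fr$. The order of that group is a product of powers of $2$ and of $q^\nu+1$, so it is prime to $\ell$. Hence $z$ is central.

Thus two characters in one block of $\Gb_\tau^A$ come from one block of $\widetilde H$. They have extensions in one block of the full product. Proposition \ref{sign} shows that their signs agree, and Corollary \ref{orbits} concludes.
\end{proof}

\begin{Pro}\label{lower}
The $\ell'$-part of $R(\cC)$ is contained in $\Omega[\cC]$.
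\end{Pro}

\begin{proof}
Suppose first that $\cC$ has positive defect. For classical $G$ we may assume $\ell$ odd, since $\Omega$ has order dividing $4$. In cases (I) and (II), the proof of Proposition \ref{classical} shows that $\cC$ contains a non-vertex type. So $\Omega_\cC$ is always generated by those of $\beta$ and $\omega_0$ which it contains. The forked ends are linear if $d$ is odd, and also under $(\dagger)$. The claim follows from Lemmas \ref{beta} and \ref{omega}.

Suppose now that $\cC=\{(\sigma,\pi)\}$ has defect zero. For an $\ell'$-group $A$, the relation (B) is trivial over $\cC$, so the classes of $\cU^A$ over $\cC$ do not depend on $\ell$. By Corollary \ref{orbits} we may therefore replace $\ell$ by a prime divisor of $(q^r-1)/(q-1)$, where $r$ is a large prime. This new prime divides neither $|\Omega|$ nor any $|\Gb_\tau|$, and $d=r$. It suffices to show that now $\Omega[\cC]=\Omega_\sigma$.

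Let $A_0$ be generated by those of $\beta$ and $\omega_0$ which lie in $\Omega_\sigma$. By the two lemmas, $A_0\subset\Omega[\cC]$. If $A_0\ne\Omega_\sigma$, then $\sigma$ is a vertex and $A_0$ has index $2$. By (C) and Corollary \ref{orbits}, an extension of $\pi$ to $\Gb_\sigma^{A_0}$ is invariant under the stabiliser $K_\sigma^\Omega$ of $\sigma$. So it extends to that stabiliser. No relation joins two distinct extensions, since $\pi$ is cuspidal and $\sigma$ is a vertex.
\end{proof}

\subsection{Joining the twists}

Let $\omega\in\Omega_\cC$ have order prime to $\ell$, and suppose that it fixes every character in the series of the types of $\cC$. We call $\omega$ \emph{obstructed} if a chain of relations (B) and (H) joins an extension of one of these characters, in $\cU^{\gen\omega}$, to its twist by a non-trivial character of $\gen\omega$.

\begin{Pro}\label{upper}
If such an $\omega$ is not in $R(\cC)$, then it is obstructed.
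\end{Pro}

\begin{proof}
The class $\cC$ has positive defect and $d>1$. Suppose that a block $b$ of some $\Gb_\tau$ meets a series of $\cC$ and contains a character moved by $\omega$. Then any block of $\Gb_\tau^{\gen\omega}$ covering $b$ is fixed by a non-trivial twist, so $\omega$ is obstructed.

By Lemma \ref{torus}, it therefore suffices to find a rational $\ell$-element $t$ of the dual of some $\Gb_\tau$ whose geometric class is moved by $\omega$, subject to one condition. Either $t$ is central and $\cC$ has a series at $\tau$, or $t$ lies in a factor on which some character of such a series is trivial. Let $\zeta$ be a root of unity of order $\ell$. When $\beta$ exists, $\beta^i$ fixes the class of $t$ if and only if $t^{q^i}$ is conjugate to $t$.

\emph{Inner type $A$.} Here $G=\mathrm{PGL}_m(D)$, with $D$ of index $r=|\gen\beta|$. The group at a vertex is $\GL_m(q^r)/\mathbb F_q^\times$, and $\ell$ divides its order. Take $t$ whose eigenvalues different from $1$ are the $\zeta^{q^{rj}}$. Then $\beta^i$ fixes its class only if $q^i\in\gen{q^r}$, that is, only if $\beta^i\in\gen{\beta^d}$.

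\emph{Classical groups.} Here $d$ is even and $\ell$ is odd. The character lattice of a maximal torus is the standard one after inverting $2$, in cases (I) and (III). So we may describe $t$ by its eigenvalues.

In cases (I) and (II), $\cC$ contains the Iwahori type. So we are in case (I), $\omega=\omega_0$, and all forked ends have type $D^-$. Some end is active for the Iwahori type, whence $e=d/2\le m+1$. There is thus a face with a factor $\SO^-_{2e}(q)$. Take $t$ of order $\ell$ in its torus of order $q^e+1$. As $t$ has no eigenvalue $\pm1$, its centraliser in $\Or_{2e}$ lies in $\SO_{2e}$. So $\omega_0$ moves its class.

In case (III) with $d\equiv2\pmod4$, the element $\omega$ exchanges the ends of $\Delta$. The class $\cC$ contains a type whose $U$ end is active and has minimal parameter. Its series at some face contains a character which is trivial on a factor $U_b(q)$ with $b\ge d/2$. Take $t$ in that factor, with non-trivial eigenvalues $\zeta^{(-q)^j}$. The element $\omega$ inverts these eigenvalues, and $-1\notin\gen{-q}$. So it moves the class of $t$.

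In case (III) with $4\mid d$, the class $\cC$ contains a type whose first end is active and has minimal parameter. If $\omega=\omega_0$, that end has type $D^-$, and we argue as in case (I) with $\SO^-_{d/2}(q^2)$. Otherwise take $t$ in a factor of the first end, with non-trivial eigenvalues $\zeta^{q^{2j}}$. The element $\omega$ raises these to the power $q$, and $q\notin\gen{q^2}$.

\emph{The groups ${}^3E_6$ and ${}^2E_7$.} Here $\omega$ generates $\Omega=\gen\beta$, and $|\Omega|$ divides $d$. If $d=|\Omega|$, take $t$ central of order $\ell$ at the vertex $x$. Otherwise \S\ref{sexc} shows that $\cC$ contains the Iwahori type. Since $\ell$ divides the order of a reductive quotient, either $G={}^2E_7$ and $d=12$, or $d$ is in the following table.
\[
\begin{array}{c|ccc|cccccc}
G&\multicolumn{3}{c|}{{}^3E_6}&\multicolumn{6}{c}{{}^2E_7}\\
d&6&9&12&4&6&8&10&14&18\\\hline
\Gb_\tau&A_1(q^3)&A_2(q^3)&{}^3D_4&A_1(q^2)&A_2(q^2)&A_3(q^2)&{}^2A_5&{}^2A_7&{}^2E_6
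\end{array}
\]
In each column $\ell$ divides $|\Gb_\tau|$ but not the order of the split $\mathbb F_q$-form of $\Gb_\tau$. Take any $t$ of order $\ell$. If its class were $\beta$-stable, it would be stable under the split Frobenius and would contain a point of the split form. This is impossible.

Finally let $G={}^2E_7$ and $d=12$. The centre of the reductive quotient at $x$ is connected, so $\Gb_x^\Omega$ maps onto the group of Proposition \ref{twelve}. That proposition gives the chain
\[(C,1)\sim(x,1)\sim(x,\sgn\,\tilde\chi)\sim(C,\sgn).\qedhere\]
\end{proof}

\subsection{Arbitrary reductive groups}\label{sgen}

\begin{proof}[Proof of Theorem \ref{B}]
By Corollary \ref{orbits}, only the formula for $\Omega[\cC]$ remains. Let $\omega\in\Omega$ have finite order prime to $\ell$, and put $A=\gen\omega$. Conjugation by $G_\ad$ preserves $\kappa$. So the maps between finite groups used below have normal image.

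Suppose that $\omega_i\in R(\cC_i)$ for all $i$. A central idempotent for $G_i$ is also one for $G_\ad$. So by Proposition \ref{lower}, the image $A'$ of $A$ lies in the group $\Omega[\cC]$ of $G_\ad$. Choose a class of $\cU^{A'}$ over $\cC$. It selects one extension $\tilde\chi$ of each unipotent character $\chi$ over $\cC$. The elements of $\cU^A$ over $\cC$ can be written uniquely as $\psi\tilde\chi$, with $\psi\in\widehat A$.

The label $\psi$ is preserved by (H) and (C), since our class is closed under these relations. Suppose that $\psi_1\tilde\chi_1\equiv\psi_2\tilde\chi_2$. The map
\[\Gb_\sigma^A\longrightarrow\Gb^{A'}_{\ad,\sigma}\times_{A'}A\]
has central kernel, so by Lemma \ref{pull}(2) the same relation holds in the fibre product. The kernel of $A\to A'$ is a central $\ell'$-subgroup there. Hence $\psi_1\psi_2^{-1}$ factors through $A'$, and freeness for $A'$ gives $\psi_1=\psi_2$. Thus $\widehat A$ acts freely on the classes, and $\omega\in\Omega[\cC]$.

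Conversely, suppose that $\omega\in\Omega[\cC]$. By Corollary \ref{orbits}, each $\omega_i$ lies in $\Omega_{\cC_i}$ and fixes the characters in the series of $\cC_i$. If some $\omega_i\notin R(\cC_i)$, Proposition \ref{upper} gives a chain for $G_i$ from a character to its twist by some $\psi\ne1$. Tensor this chain with fixed extensions on the other factors, and pull it back to $G$. By Lemma \ref{pull}(1) we obtain a chain in $\cU^A$. Since $A$ maps onto $\gen{\omega_i}$, the character $\psi$ is non-trivial on $A$. This contradicts Corollary \ref{orbits}.
\end{proof}

\section{Some examples}\label{sex}

We end by spelling out the two theorems for a few groups.

\subsection{Symplectic groups}

For $\mathrm{Sp}_{2n}$ we have $\Omega=1$ and $m=n-s(s+1)-s'(s'+1)$. When $d$ is even, the failure of \eqref{active} at both ends is the pair of inequalities found in \cite{Lan}.

\subsection{Inner forms of $\mathrm{PGL}_n$}

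Let $D$ be a central division algebra of index $r$, and put $g=\gcd(d,r)$. The group $\mathrm{PGL}_m(D)$ has a single type. Its number of unipotent $\ell$-blocks is the $\ell'$-part of $r$ if $d>gm$, and the $\ell'$-part of $r/g$ otherwise. So the factors constructed in \cite{Lan} need not be blocks when $G$ is not simply connected.

\subsection{Exceptional groups at bad primes}

For the split simply connected groups, Theorem \ref{A} and the degrees in \cite[\S13.9]{Car} give the following numbers of unipotent $\ell$-blocks.
\[
\begin{array}{l|ccccc}
&G_2&F_4&E_6&E_7&E_8\\\hline
\text{number of types}&5&9&8&8&19\\\hline
\ell=2&3&3&7&3&7\\
\ell=3,\ d=1&2&6&2&6&11\\
\ell=3,\ d=2&1&3&1&1&7
\end{array}
\]
For $E_8$ and $\ell=5$ there are $14$, $5$ or $10$ blocks, according as $d=1$, $2$ or $4$.

The seven classes of $E_8$ for $\ell=2$ are as follows. Four are the singletons $\{E_8[\zeta]\}$, with $\zeta$ of order $5$. Two are the sets $\{E_6[\theta^j],E_8[\theta^j],E_8[-\theta^j]\}$, for $j=1,2$. The last consists of the nine remaining types.

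\begin{thebibliography}{HKSS}
\bibitem[BR]{BR} C.~Bonnaf\'e and R.~Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES 97 (2003).
\bibitem[Bra]{Bra} R.~Brauer, \emph{On blocks and sections in finite groups II}, Amer. J. Math. 90 (1968).
\bibitem[BMM]{BMM} M.~Brou\'e, G.~Malle and J.~Michel, \emph{Generic blocks of finite reductive groups}, Ast\'erisque 212 (1993).
\bibitem[CE94]{CE94} M.~Cabanes and M.~Enguehard, \emph{On unipotent blocks and their ordinary characters}, Invent. Math. 117 (1994).
\bibitem[CE04]{CE04} M.~Cabanes and M.~Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge Univ. Press, 2004.
\bibitem[Car]{Car} R.~W.~Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem[Cui]{Cui} P.~Cui, \emph{$\ell$-modular blocks of $\Rep_k(\mathrm{SL}_n(F))$}, arXiv:2312.05954.
\bibitem[Dat]{Dat} J.-F.~Dat, \emph{Equivalences of tame blocks for $p$-adic linear groups}, Math. Ann. 371 (2018).
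\bibitem[DF]{DF} J.-F.~Dat and J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
\bibitem[DL]{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[Dud]{Dud} O.~Dudas, \emph{Coxeter orbits and Brauer trees}, arXiv:1011.5476.
\bibitem[En]{En} M.~Enguehard, \emph{Sur les $\ell$-blocs unipotents des groupes r\'eductifs finis quand $\ell$ est mauvais}, J. Algebra 230 (2000).
\bibitem[GM]{GM} M.~Geck and G.~Malle, \emph{The character theory of finite groups of Lie type}, Cambridge Univ. Press, 2020.
\bibitem[HR]{HR} T.~Haines and M.~Rapoport, \emph{On parahoric subgroups}, Adv. Math. 219 (2008).
\bibitem[Hel]{Helm} D.~Helm, \emph{The Bernstein center of the category of smooth $W(k)[\GL_n(F)]$-modules}, Forum Math. Sigma 4 (2016).
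\bibitem[HKSS]{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713.
\bibitem[KM]{KM} R.~Kessar and G.~Malle, \emph{Jordan correspondence and block distribution of characters}, arXiv:2311.13510.
\bibitem[La18]{Lan1} T.~Lanard, \emph{Sur les $\ell$-blocs de niveau z\'ero des groupes $p$-adiques}, Compos. Math. 154 (2018).
\bibitem[La20]{Lan} T.~Lanard, \emph{Unipotent $\ell$-blocks for simply-connected $p$-adic groups}, arXiv:2011.01165.
\bibitem[Lu76]{Lus76} G.~Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).
\bibitem[Lu78]{Lus78} G.~Lusztig, \emph{Representations of finite Chevalley groups}, CBMS Regional Conf. Ser. 39, 1978.
\bibitem[Mor]{Mor} L.~Morris, \emph{Level zero $G$-types}, Compos. Math. 118 (1999).
\bibitem[Nav]{Nav} G.~Navarro, \emph{Characters and blocks of finite groups}, Cambridge Univ. Press, 1998.
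\bibitem[RS]{RSF} L.~Ruhstorfer and A.~A.~Schaeffer Fry, \emph{Galois automorphisms and blocks covering unipotent blocks}, arXiv:2602.14902.
\bibitem[SS]{SS} V.~S\'echerre and S.~Stevens, \emph{Block decomposition of the category of $\ell$-modular smooth representations of $\GL_n(F)$ and its inner forms}, arXiv:1402.5349.
\bibitem[Ti74]{Ti74} J.~Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. 386, 1974.
\bibitem[Ti79]{Ti79} J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, part 1, 1979.
\bibitem[Vig]{Vig} M.-F.~Vign\'eras, \emph{Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. 4 (1998).
\end{thebibliography}

\end{document}
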